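\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fe}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\numberwithin{equation}{section}

\begin{document}

\title[Divergence of the Birkhoff normal form for gKdV]{Divergence of the Birkhoff normal form for the periodic generalized KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

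\begin{abstract}
We prove that the Birkhoff normal form of the generalized KdV equation on the circle is divergent. This holds at the zero solution for the nonlinearities $\pm u^k$ with any $k\ge4$, and at all but countably many constant solutions for any polynomial nonlinearity of degree at least four. The statement concerns the normal form itself, and not only the transformation leading to it. It holds in every Sobolev space and for every choice of the translation invariant normalization. We identify power series in one action that all normal forms have in common, and we show that their radii of convergence accumulate at zero. The singularities are poles, caused by resonances between four short waves and a small travelling wave.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The generalized Korteweg--de Vries (gKdV) equation is a basic model of a Hamiltonian dispersive equation. We consider it on the torus $\T=\R/2\pi\Z$:
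\begin{equation}\label{model}
\partial_tu+\partial_x^3u=\partial_xf(u),\qquad t\in\R,\ x\in\T,
\end{equation}
where $f$ is a real polynomial of degree $k$. Every constant is an elliptic equilibrium of \eqref{model}. Near such an equilibrium, the non-resonant terms of the Hamiltonian can be removed order by order through symplectic changes of variables. The formal series that remains is the \emph{Birkhoff normal form}. Its truncations are a main tool for the long-time analysis of Hamiltonian PDEs; see Bambusi and Gr\'ebert \cite{BG} and, for \eqref{model}, Bernier and Gr\'ebert \cite{BeG}. This paper asks whether the full series converges.

There are two convergence problems, one for the transformation and one for the normal form. In finite dimension, the transformation diverges generically by a theorem of Siegel \cite{Siegel}, and it can be chosen convergent for non-resonant integrable systems by a theorem of Ito \cite{Ito}. Divergence of the normal form is a stronger property, since a divergent transformation may produce a convergent series. Whether it can occur at all was asked by Eliasson \cite{Eliasson}. P\'erez-Marco \cite{PM} proved that, for a given non-resonant quadratic part, the normal form is either always convergent or generically divergent. Divergent examples were constructed by Gong \cite{Gong} for Liouville frequencies and by Fayad \cite{Fayad} for arbitrary non-resonant frequencies, and Krikorian \cite{Krikorian} proved generic divergence. These results concern generic Hamiltonians, or Hamiltonians built for the purpose, and they do not decide the question for a prescribed equation.

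For PDEs, convergence is known in integrable cases such as the KdV equation $k=2$; see Kappeler and P\"oschel \cite{KP} and Kuksin and Perelman \cite{KuP}. To our knowledge, divergence of the normal form has not been proved for a non-integrable equation of mathematical physics such as \eqref{model}. There are two difficulties. The linear frequencies $n^3$ are resonant, so the normal form is not unique, and all choices have to be excluded. Moreover, every non-zero divisor is an integer, so the divergence cannot come from small divisors at the equilibrium.

Our main idea is to expand around the small travelling waves $\varphi=2\eps\cos x+O(\eps^2)$ instead. In the frame of such a wave, the mode $n$ has a frequency $\omega_n(\eps)$ that is close to $n^3-\theta(\eps)n$, with $\theta(0)=1$. We take four large integers with
$$
n_1+n_2+n_3+n_4=m,\qquad n_1^3+n_2^3+n_3^3+n_4^3=\Omega,\qquad 0<\frac{\Omega}{m}-1\ll1 .
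$$
They are not resonant at $\eps=0$, but they become resonant when $\theta(\eps)$ is close to $\Omega/m$. Let $I_n$ denote the actions, and regard the coefficient of $I_{n_1}I_{n_2}I_{n_3}$ in the normal form as a power series in $I_1\approx\eps^2$. We show that it is a meromorphic function whose singular part is, to leading order,
$$
-\,\frac{n_1n_2n_3n_4\,V_m(\eps)^2}{\omega_{n_1}(\eps)+\omega_{n_2}(\eps)+\omega_{n_3}(\eps)+\omega_{n_4}(\eps)} .
$$
Here $V_m$ is the $m$-th Fourier coefficient of $f'''$ evaluated on the wave. It is extremely small, and we have to know that it is not cancelled by the other interactions. For this we solve a Pell equation, which lets the $n_l$ tend to infinity while $m$ and $\Omega$ stay fixed. The other interactions then disappear in the limit.

Two ideas are borrowed. That a resonance reached by varying an action limits the convergence of the normal form is the mechanism behind the examples in \cite{Fayad,FF}, where the coupling terms are chosen freely. That a non-zero amplitude on a resonance is an obstruction goes back to Poincar\'e and, for waves, to Zakharov and Schulman \cite{ZS}. The main results are \textbf{Theorem \ref{thm:power}} and \textbf{Theorem \ref{thm:general}}.

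Section \ref{sec:setting} introduces the normal forms, the travelling waves and the quartets, and states the results. Section \ref{sec:pole} establishes the pole. Section \ref{sec:nonvanishing} shows that $V_m\neq0$ and completes the proofs. Section \ref{sec:conclusion} concludes.

\section{Birkhoff normal forms: definition and resonant quartets}\label{sec:setting}

\subsection{Some notations and facts}
We write $\int$ for the average over $\T$, $\wh w(n)=w_n=\int w\,\fe^{-inx}$ and $\Pi w=w-\int w$. The operator $\partial_x^{-1}$ acts on functions of mean zero. All functions are complex valued. We denote by $\cT$ the space of trigonometric polynomials of mean zero, and by $\cW$ the Wiener algebra with the norm $\|w\|=\sum_n|\wh w(n)|$.

The mean of a solution is conserved. We fix $c\in\R$, write $u=c+v$ with $\int v=0$, and put
$$
h(v)=f(c+v)-f(c)-f'(c)v,\qquad
H(v)=\int\Big(\frac12v_x^2+\int_0^vh\Big),\qquad P(v)=\frac12\int v^2 .
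$$
The symplectic form is $\varpi(a,b)=\int a\,\partial_x^{-1}b$, and the vector field $X_F$ of a functional $F$ is defined by $dF[b]=\varpi(b,X_F)$. Thus
$$
\wh{X_F}(n)=in\frac{\partial F}{\partial v_{-n}},\qquad X_H(v)=\partial_x\big(-v_{xx}+h(v)\big),\qquad X_P(v)=\partial_xv .
$$
Up to a constant, the Hamiltonian of \eqref{model} is $H+f'(c)P$. The transformations below preserve $P$, so we work with $H$. The actions are $I_n=v_nv_{-n}/n$ for $n\ne0$.

A \emph{formal symplectic transformation} is a formal series $\Phi=\mathrm{id}+\Phi_2+\Phi_3+\cdots$ with $\Phi^*\varpi=\varpi$, where each $\Phi_j:\cT\to\cT$ is a homogeneous polynomial map of degree $j$ that commutes with translations. No bounds on the $\Phi_j$ are assumed. The series $Z=H\circ\Phi$ is a \emph{Birkhoff normal form at $c$} if it contains only monomials $v_{j_1}\cdots v_{j_p}$ with
\begin{equation}\label{resonant}
j_1+\cdots+j_p=0,\qquad j_1^3+\cdots+j_p^3=0 .
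\end{equation}
Normal forms exist by the usual Lie series construction. They are not unique, because \eqref{resonant} has non-trivial solutions such as $(8,7,-9,-5,-1)$.

\begin{lemma}\label{lem:facts}
Let $\Phi$ be a formal symplectic transformation and $Z=H\circ\Phi$. Then
$$
X_H(\Phi(v))=\Phi'(v)X_Z(v),\qquad \partial_x\Phi(v)=\Phi'(v)\partial_xv,\qquad P\circ\Phi=P,
$$
and there is a formal series $F$ such that $\varpi(\Phi(v),\Phi'(v)b)=\varpi(v,b)+dF(v)[b]$.
\end{lemma}
\begin{proof}
The first identity follows from $\Phi^*\varpi=\varpi$ and the formal invertibility of $\Phi'(v)$. The second expresses that $\Phi$ commutes with translations. Together with the first identity for $P$ in place of $H$, it gives $X_{P\circ\Phi}=X_P$, hence the third. Finally, the one-form $b\mapsto\varpi(\Phi(v),\Phi'(v)b)-\varpi(v,b)$ is closed, and integration along rays gives $F$.
\end{proof}

\subsection{Travelling waves}
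For small complex $\eps$, we solve
\begin{equation}\label{wave}
-\varphi''+\Pi h(\varphi)=\sigma_0\varphi,\qquad \varphi \text{ even},\qquad \wh\varphi(\pm1)=\eps .
\end{equation}
In Fourier variables this reads
\begin{equation}\label{wave-fixed}
\sigma_0=1+\eps^{-1}\wh{h(\varphi)}(1),\qquad
\wh\varphi(n)=-\frac{\wh{h(\varphi)}(n)}{n^2-\sigma_0}\quad(|n|\ge2).
\end{equation}
Since $h(v)=O(v^2)$, this is a contraction for $\varphi/\eps$ near $2\cos x$ in $\cW$. We obtain $\varphi=2\eps\cos x+O(\eps^2)$ and $\sigma_0$, holomorphic in a disc $\D=\{|\eps|<\eps_0\}$. They also depend holomorphically on the coefficients of $h$, and $\eps_0$ is uniform when these are bounded. By uniqueness, replacing $\eps$ by $-\eps$ translates $\varphi$ by $\pi$. We set
\begin{equation}\label{def-theta}
\theta=\sigma_0-\int h'(\varphi),\qquad q=\Pi h'(\varphi),\qquad d(n)=n^3-\theta n,\qquad V_m=\wh{h'''(\varphi)}(m).
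\end{equation}
Then $\theta$ is even in $\eps$, $\theta(0)=1$ and $V_m=V_{-m}$. The linearization of $X_H-\sigma_0\partial_x$ at $\varphi$, acting on functions of mean zero, is
$$
\cL w=\partial_x(-w''-\theta w+qw),\qquad \wh{\cL w}(j)=id(j)\wh w(j)+ij\,\wh{qw}(j).
$$

\subsection{Resonant quartets}
For a positive integer $t\equiv21\pmod{35}$, let
$$
D=108t^6+3t^2+1,\qquad \xi_0=1296t^9,\qquad \eta_0=108t^6-3t^2-1,\qquad \gamma=\xi_0+\eta_0\sqrt D .
$$
Since $D\equiv2\pmod5$, $D$ is not a square. Hence $\Z[\sqrt D]$ has a unit $\mathfrak u>1$ of norm one. For $r\ge0$, define integers $\xi_r,\eta_r$ by $\xi_r+\eta_r\sqrt D=\gamma\mathfrak u^{3r}$, and put
\begin{equation}\label{quartet}
(n_1,n_2,n_3,n_4)=(\xi_r-1,\ -\xi_r-1,\ D+\eta_r,\ D-\eta_r).
\end{equation}
The norm $R=\xi_r^2-D\eta_r^2$ does not depend on $r$. Therefore, neither do
$$
m=\sum_{l=1}^4 n_l=2D-2,\qquad \Omega=\sum_{l=1}^4 n_l^3=2(D^3-1)-6R .
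$$
For $r=0$ we have $n_1^3+n_2^3+n_3^3=-2$, which is an instance of a classical identity for sums of three cubes (see \cite{Mordell}), and $n_4=6t^2+2$. Thus
\begin{equation}\label{delta}
m=216t^6+6t^2,\qquad \Omega=(6t^2+2)^3-2,\qquad \delta_t:=\frac\Omega m-1=\frac{216t^4+66t^2+6}{216t^6+6t^2}.
\end{equation}
In particular, $m$ is even, $\delta_t>0$, and $\delta_t\to0$ as $t\to\infty$. We also note that
\begin{equation}\label{mod7}
D\equiv1,\qquad R\equiv-1\pmod 7,
\end{equation}
and that the cubes modulo $7$ are $0$ and $\pm1$.

\subsection{Main divergence results}
Let $Z$ be a normal form, and let $n_1,n_2,n_3$ be non-zero integers such that $1,|n_1|,|n_2|,|n_3|$ are distinct. We define the power series
$$
S_{n_1,n_2,n_3}(I)=\sum_{j\ge0}\big(\text{coefficient of }I_1^jI_{n_1}I_{n_2}I_{n_3}\text{ in }Z\big)\,I^j .
$$

\begin{theorem}\label{thm:power}
Let $f(u)=\pm u^k$ with $k\ge4$, and let $c=0$. For every $\delta>0$ there are $n_1,n_2,n_3$ such that the series $S_{n_1,n_2,n_3}$ is the same for all Birkhoff normal forms at $c$, and its radius of convergence is less than $\delta$.
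\end{theorem}

\begin{theorem}\label{thm:general}
Let $f$ be any real polynomial of degree $k\ge4$. Then the conclusion of Theorem \ref{thm:power} holds for all $c\in\R$ outside a countable set.
\end{theorem}

\begin{corollary}\label{cor}
In the situation of either theorem, no Birkhoff normal form at $c$ is the Taylor series of an analytic function near the origin of the mean-zero subspace of $H^s(\T)$, for any $s\in\R$. The same holds for any normed space that contains $\cT$.
\end{corollary}

\begin{remark}
If $k\le3$, then $h'''$ is constant and $V_m=0$ for all $m\neq0$, so the obstruction disappears. This agrees with the convergence for KdV \cite{KP}.
\end{remark}

\begin{remark}
The modes $n_1,n_2,n_3$ depend on $\delta$, so the divergence that we prove is an infinite-dimensional effect. We do not decide whether $Z$ diverges on a fixed finite set of modes, nor whether the exceptional set in Theorem \ref{thm:general} is empty.
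\end{remark}

\section{The pole analysis}\label{sec:pole}

This section proves the following criterion.

\begin{proposition}\label{prop}
There is $\eps_0>0$, depending only on $h$, with the following property. Suppose that, for some $t$ and some $0<|\eps_*|<\eps_0$,
\begin{equation}\label{criterion}
\theta(\eps_*)=1+\delta_t,\qquad V_m(\eps_*)\neq0 .
\end{equation}
Then, for all large $r$, the series $S_{n_1,n_2,n_3}$ associated with \eqref{quartet} is the same for all normal forms, and its radius of convergence is at most $3|\eps_*|^2$.
\end{proposition}

We shall decrease $\eps_0$ finitely many times, independently of $t$ and $r$. In particular, we assume on $\D$ that $|\theta|\le\frac54$, that $\|q\|$ is smaller than a small absolute constant, and that $p(\eps):=P(\varphi)=\eps^2+O(\eps^4)$ satisfies
\begin{equation}\label{p}
|p(\eps)|\le2|\eps|^2,\qquad p'(\eps)\ne0\quad\text{for }\eps\ne0 .
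\end{equation}
From Subsection \ref{sec:nonres} on, $t$ is fixed, $r\to\infty$ and $N=\xi_r$. The symbols $O$ and $o$ are uniform in $\eps\in\D$ and may depend on $t$. For functions, they refer to the norm of $\cW$.

\subsection{Some tool lemmas}
For $|n|\ge2$ and $j\ne0,n$, we have
$$
|d(n)-d(j)|=|n-j|\,|n^2+nj+j^2-\theta|\ge\tfrac14(n^2+j^2).
$$
Consequently,
\begin{equation}\label{gap}
|\lambda-d(n)|\le\tfrac18n^2\quad\Longrightarrow\quad|\lambda-d(j)|\ge\tfrac18(n^2+j^2)\quad\text{for all }j\ne0,n .
\end{equation}

\begin{lemma}\label{lem:floquet}
For $|n|\ge2$ there are $e_n\in\cW$ of mean zero and $\omega_n\in\C$, holomorphic on $\D$, such that
$$
\cL e_n=i\omega_ne_n,\quad \wh{e_n}(n)=1,\quad \|e_n-\fe^{inx}\|\le\frac{C\|q\|}{|n|},\quad|\omega_n-d(n)|\le C\|q\|^2,
$$
where $C$ is absolute. Moreover, $\omega_{-n}=-\omega_n$, and $\omega_n-d(n)\to0$ uniformly on $\D$ as $|n|\to\infty$.
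\end{lemma}
\begin{proof}
Write $e_n=\fe^{inx}+g$ with $\wh g(n)=0$. Since $\wh q(0)=0$, the eigenvalue equation is
\begin{equation}\label{eigen-fixed}
\omega_n=d(n)+n\,\wh{qg}(n),\qquad \wh g(j)=\frac{j\,\wh{qe_n}(j)}{\omega_n-d(j)}\quad(j\ne0,n).
\end{equation}
By \eqref{gap}, the multiplier $j/(\omega_n-d(j))$ is bounded by $4/|n|$ as long as $\|g\|\le1$. So \eqref{eigen-fixed} is a contraction on the unit ball, and the two bounds follow. As $q$ is even, $e_{-n}(x)=e_n(-x)$ and $\omega_{-n}=-\omega_n$.

Inserting the second equation of \eqref{eigen-fixed} into the first gives
$$
\omega_n-d(n)=\sum_{j\ne0}\wh q(j)\wh q(-j)\,\frac{n(n+j)}{\omega_n-d(n+j)}+O(|n|^{-1}),
$$
where the term $j=-n$ is zero. The fraction is bounded and tends to $-1/(3j)$. The limit of the sum is therefore zero, by the symmetry $j\mapsto-j$. By Vitali's theorem, the convergence is uniform after $\eps_0$ is decreased.
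\end{proof}

\begin{lemma}\label{lem:border}
Let $G:\D\to\cW$ be holomorphic.
\begin{itemize}
\item[(i)] Let $|n|\ge2$, and let $\lambda$ be holomorphic on $\D$ with $|\lambda-d(n)|\le n^2/8$. Then
$$
(i\lambda-\cL)w+ib\,e_n=\partial_xG,\qquad \wh w(0)=\wh w(n)=0
$$
has a unique solution $(w,b)\in\cW\times\C$. It is holomorphic on $\D$, and $|b-n\wh G(n)|\le C\|G\|$.
\item[(ii)] The problem
$$
-\cL w+b\,\varphi'/\eps=\partial_xG,\qquad \wh w(0)=\wh w(\pm1)=0,
$$
with the equation at the frequency $-1$ omitted, has a unique solution $(w,b)\in\cW\times\C$. It is holomorphic on $\D$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The equations are $b=n\,\wh{(qw+G)}(n)$ and
$$
\wh w(j)=\frac{j\,\wh{(qw+G)}(j)-b\,\wh{e_n}(j)}{\lambda-d(j)}\qquad(j\ne0,n).
$$
By \eqref{gap} and Lemma \ref{lem:floquet}, they are solved by a Neumann series, and $\|w\|\le C\|G\|/|n|$. This gives the bound for $b$.

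(ii) The equations are $b=\wh{(qw+G)}(1)$ and
$$
(j^2-\theta)\wh w(j)=b\,\wh\varphi(j)/\eps-\wh{(qw+G)}(j)\qquad(|j|\ge2).
$$
A Neumann series applies again, since $\|q\|$ is small and $\varphi/\eps$ is bounded.
\end{proof}

The next lemma uses Schmidt's subspace theorem \cite{Schmidt}: \emph{if $L_1,\dots,L_n$ are linearly independent linear forms in $n$ variables with algebraic coefficients and $\kappa>0$, then the points $\mathbf x\in\Z^n\setminus\{0\}$ with $|L_1(\mathbf x)\cdots L_n(\mathbf x)|<|\mathbf x|^{-\kappa}$ lie in finitely many proper rational subspaces.}

\begin{lemma}\label{lem:schmidt}
Let $\lambda_0,\lambda_1$ be real algebraic numbers with $\lambda_0\notin\Q(\sqrt D)$. There is no sequence of integer triples $(\xi,\eta,j)$ with $\xi\to\infty$ and
$$
\eta=\xi/\sqrt D+O(1/\xi),\qquad j=\lambda_0\xi+\lambda_1+O(1/\xi).
$$
\end{lemma}
\begin{proof}
At $\mathbf x=(1,\xi,\eta,j)$, the product of the four forms $x_0$, $x_1$, $x_2-x_1/\sqrt D$ and $x_3-\lambda_0x_1-\lambda_1x_0$ is $O(1/\xi)$. Hence a subsequence satisfies a non-trivial rational relation $b_0+b_1\xi+b_2\eta+b_3j=0$. Dividing by $\xi$ gives $b_1+b_2/\sqrt D+b_3\lambda_0=0$. So $b_1=b_2=b_3=0$, and then $b_0=0$, a contradiction.
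\end{proof}

\subsection{Absence of other resonances}\label{sec:nonres}
We call $a\in\{0,\pm1\}^3$ a \emph{weight}, and we denote by $|a|$ the number of its non-zero entries. Put
$$
\lambda_a=\sum_{l=1}^3a_l\omega_{n_l},\qquad M_a=\sup_{\eps\in\D}\ \sup_{j\ne0}\frac{|j|}{|\lambda_a-d(j)|}.
$$

\begin{lemma}\label{lem:nonres}
If $|a|=2$, then $M_a\to0$ as $r\to\infty$. If $|a|=3$ and $a\ne\pm(1,1,1)$, then $M_a\le1$ for large $r$. Moreover, for large $r$,
\begin{equation}\label{nonres0}
\sum_{l=1}^3a_l(n_l^3-n_l)\neq j^3-j\qquad\text{for all }|a|\ge2\text{ and }j\in\Z\setminus\{0\}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Lambda=\sum a_ln_l^3$ and $L=|\Lambda|^{1/3}$. In Cases 1 and 2 below we have $L\to\infty$ and $\lambda_a=\Lambda+O(L)$. Treating $|j|\le2L$ and $|j|>2L$ separately, we see that $M_a\to0$ provided $\min_j|\Lambda-j^3|/L\to\infty$. If this last property fails, then along a subsequence there are integers
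\begin{equation}\label{close}
j=\Lambda^{1/3}+O(1/L).
\end{equation}
We exclude \eqref{close} by Lemma \ref{lem:schmidt}. Note that the norm of a cube in $\Q(\sqrt D)$ is a rational cube.

\emph{Case 1: $|a|\ge2$ and $a_1\ne a_2$.} Since $\eta_r=\xi_r/\sqrt D+O(1/N)$, we have
$$
\Lambda=c_0\xi_r^3+c_1\xi_r^2+O(N),\qquad c_0=a_1-a_2+a_3D^{-3/2},\qquad c_1\in\Q(\sqrt D).
$$
The norm of $c_0$ is $4$, $(D^3-1)/D^3$ or $(4D^3-1)/D^3$. None of these is a cube, the last one by \eqref{mod7}. Thus $\lambda_0=c_0^{1/3}\notin\Q(\sqrt D)$. Now \eqref{close} reads $j=\lambda_0\xi_r+c_1/(3\lambda_0^2)+O(1/N)$, which is impossible.

\emph{Case 2: $a=\pm(1,1,0)$.} We may take the plus sign. As $n_1+n_2=-2$, we have $\lambda_a=\Lambda+O(1)$, where
$$
\Lambda=-6\xi_r^2-2=-\tfrac32\gamma^2\mathfrak u^{6r}+O(1).
$$
Write $\mathfrak u^{2r}=\xi+\eta\sqrt D$ with integers $\xi,\eta$. Then $\eta=\xi/\sqrt D+O(1/\xi)$ and $\mathfrak u^{2r}=2\xi+O(1/\xi)$. So \eqref{close} reads $j=-(12\gamma^2)^{1/3}\xi+O(1/\xi)$. The norm of $12\gamma^2$ is $144R^2\equiv4\pmod7$, which is not a cube. This is impossible again.

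\emph{Case 3: $a=\pm(1,1,-1)$.} We take the plus sign and put $j_0=-n_3-2D$. From $n_4=2D-n_3$ we get
$$
\Lambda-j_0^3=\Omega+(n_3-2D)^3+(n_3+2D)^3-2n_3^3=\Omega+24D^2n_3,
$$
while $n_1+n_2-n_3-j_0=m$. Hence $\lambda_a-d(j_0)=24D^2n_3+O(1)$. Together with \eqref{gap} for $n=j_0$, this gives $M_a\le1$ for large $r$.

At $\eps=0$, these bounds give \eqref{nonres0} for $a\ne\pm(1,1,1)$. For $a=(1,1,1)$, the left side of \eqref{nonres0} is $j_1^3-j_1+\Omega-m$ with $j_1=-n_4$. Since $0<\Omega-m\le j_1^2/8$ for large $r$, the claim follows from \eqref{gap}. The opposite weight is symmetric.
\end{proof}

In Fourier variables, the equation $(i\lambda_a-\cL)w=\partial_xG$ is $\wh w(j)=j\,\wh{(qw+G)}(j)/(\lambda_a-d(j))$. Hence, for $|a|\ge2$ and $a\ne\pm(1,1,1)$, it has a unique solution of mean zero. This solution is holomorphic on $\D$ if $G$ is, and
\begin{equation}\label{resolvent}
\|w\|\le2M_a\|G\| .
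\end{equation}

\subsection{A formal invariant torus}
Let $Z=H\circ\Phi$ be any normal form. We work in the algebra
$$
\A=\C[z_1,z_{-1},z_2,z_{-2},z_3]\big/\big(z_1^2,z_{-1}^2,z_2^2,z_{-2}^2,z_3^2\big),\qquad y_1=z_1z_{-1},\quad y_2=z_2z_{-2}.
$$
A non-zero monomial $\alpha$ has the weight $a$, where $a_l$ is the degree of $\alpha$ in $z_l$ minus its degree in $z_{-l}$. The monomials of weight zero are $1,y_1,y_2,y_1y_2$. We define derivations of $\A$ by $\Theta_l\alpha=ia_l\alpha$, and we put $n_{-l}=-n_l$. Consider
$$
v=\zeta_+\fe^{ix}+\zeta_-\fe^{-ix}+\sum_{l\in\{\pm1,\pm2,3\}}\zeta_l\fe^{in_lx},\qquad \zeta_\pm=\eps b_\pm,\quad \zeta_l=z_lb_l,
$$
where $b_\pm,b_l\in\A[[\eps]]$ have weight zero and constant term $1$. Then $U=\Phi(v)$ is a well-defined element of $\A\otimes\cT[[\eps]]$. We write $U=\sum_\alpha U_\alpha\alpha$, and use the same subscript notation for other elements.

Since $\Phi$ commutes with translations, the Fourier coefficients at $\pm1$ of the weight-zero part of $U$ have the form $\zeta_\pm(1+\cdots)$. The dots stand for series without constant term in $\zeta_+\zeta_-$, $\zeta_1\zeta_{-1}$ and $\zeta_2\zeta_{-2}$. Likewise, the Fourier coefficient at $n_l$ of the part of $U$ with the weight of $z_l$ is $\zeta_l(1+\cdots)$. By the formal implicit function theorem, we can choose $b_\pm$ and $b_l$ so that
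\begin{equation}\label{normalization}
\text{these Fourier coefficients equal $\eps$ and $z_l$, respectively.}
\end{equation}

Let $Z^0$ be the part of $Z$ that consists of products of actions. We regard it as a series in $I_1,I_{n_1},I_{n_2},I_{n_3}$ and the remaining actions, and evaluate its derivatives at $v$. Note that $I_{n_3}=0$ at $v$.

\begin{lemma}\label{lem:torus}
Let $\sigma=\partial Z^0/\partial I_1$ and $\nu_l=\partial Z^0/\partial I_{n_l}-n_l\sigma$ for $l=1,2,3$. For large $r$,
\begin{equation}\label{torus}
X_H(U)=\sigma\,\partial_xU+\sum_{l=1}^3\nu_l\,\Theta_lU .
\end{equation}
Moreover, if $[\,\cdot\,]_0$ denotes the part of weight zero, the actions of $v$ are
\begin{equation}\label{actions}
I_{n_l}=\tfrac12\big[\varpi(U,\Theta_lU)\big]_0\quad(l=1,2),\qquad I_1=[P(U)]_0-n_1I_{n_1}-n_2I_{n_2}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{resonant}, a monomial of weight $a$ in the $\zeta$'s can occur in $\wh{X_Z(v)}(j)$ only if $\sum a_l(n_l^3-n_l)=j^3-j$. Here we use that the modes $\pm1$ do not contribute to $n^3-n$. By \eqref{nonres0}, either $a=0$ and $j=\pm1$, or $a$ is the weight of some $z_l$ and $j=n_l$. The first condition in \eqref{resonant} then shows that the monomial comes from a product of actions in $Z$. Hence, for $n\in\{1,n_1,n_2,n_3\}$,
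$$
\wh{X_Z(v)}(\pm n)=\pm i\,\frac{\partial Z^0}{\partial I_n}\,v_{\pm n},
$$
and all other Fourier coefficients vanish. That is, $X_Z(v)=\sigma\partial_xv+\sum\nu_l\Theta_lv$. Applying $\Phi'(v)$ and Lemma \ref{lem:facts} gives \eqref{torus}.

By the same lemma, $\varpi(U,\Theta_lU)=\varpi(v,\Theta_lv)+\Theta_l(F(v))$. The first term on the right equals $2I_{n_l}$, and the second has no part of weight zero. The formula for $I_1$ follows from $P(U)=P(v)$.
\end{proof}

We now show that \eqref{torus} and \eqref{normalization} determine everything we need, with no reference to $\Phi$.

\begin{lemma}\label{lem:holo}
Let $r$ be large. If $\alpha$ is not divisible by $z_1z_2z_3$, then $U_\alpha$ is the Taylor series of a holomorphic map $\D\to\cW$ that does not depend on $\Phi$. All coefficients of $\sigma$, and the coefficients $\nu_{l,\beta}$ of $\nu_l$ with $\beta\in\{1,y_1,y_2\}$ and $\beta\neq y_l$, are also holomorphic on $\D$ and independent of $\Phi$.
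\end{lemma}
\begin{proof}
The coefficient of the monomial $1$ in \eqref{torus} gives \eqref{wave-fixed}, and the coefficient of $z_l$ gives \eqref{eigen-fixed}. These equations determine their formal solutions order by order in $\eps$. So the constant terms in $\A$ of $U$, $\sigma$ and $\nu_l$ are $\varphi$, $\sigma_0$ and $\omega_{n_l}$, and $U_{z_l}=e_{n_l}$.

For a monomial $\alpha$ of degree at least two and of weight $a$, equation \eqref{torus} gives
\begin{equation}\label{recursion}
(i\lambda_a-\cL)U_\alpha+\sum_{\beta}\Big(\sigma_\beta\partial_x+i\sum_{l=1}^3a_l\nu_{l,\beta}\Big)U_{\alpha/\beta}
=\partial_x\big(h(U)_\alpha-h'(\varphi)U_\alpha\big).
\end{equation}
The sum runs over those $\beta\in\{y_1,y_2,y_1y_2\}$ that divide $\alpha$. The right side involves only proper divisors of $\alpha$. If $y_l$ divides $\beta$, then $a_l=0$, so $\nu_{l,\beta}$ does not occur. We argue by induction on the degree of $\alpha$. All terms that are already known have mean zero, and we collect them in the form $\partial_xG$.
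\begin{itemize}
\item If $a=0$, the new unknowns are $U_\alpha$ and $\eps\sigma_\alpha$. By \eqref{normalization}, they solve the problem in Lemma \ref{lem:border}(ii).
\item If $\alpha=z_{\pm l}\beta$ with $\beta$ of weight zero, the new unknowns are $U_\alpha$ and $\pm\nu_{l,\beta}$. By \eqref{normalization}, they solve the problem in Lemma \ref{lem:border}(i) with $n=\pm n_l$ and $\lambda=\omega_n$.
\item If $|a|\ge2$, the only new unknown is $U_\alpha$. Since $a\ne\pm(1,1,1)$, it is given by the solution in \eqref{resolvent}.
\end{itemize}
In each case the problem has a holomorphic solution. It is also uniquely solvable at $\eps=0$, so its formal solution is unique and equals the Taylor series of the holomorphic one. Finally, $\sigma_\alpha$ is a power series and $\eps\sigma_\alpha$ is holomorphic, so $\sigma_\alpha$ is holomorphic.
\end{proof}

\subsection{The pole}
Let
$$
\Delta(\eps)=\omega_{n_1}+\omega_{n_2}+\omega_{n_3}+\omega_{n_4}.
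$$
By Lemma \ref{lem:floquet},
\begin{equation}\label{Delta}
\Delta=\Omega-\theta m+o(1),\qquad \Delta(0)=\Omega-m\ne0 .
\end{equation}

\begin{lemma}\label{lem:pole}
For large $r$, the coefficient $\nu_{3,y_1y_2}$ does not depend on $\Phi$, and
$$
\nu_{3,y_1y_2}=\frac{B}{\Delta}+B_0,\qquad B=-n_3n_4\big(V_m^2+o(1)\big),
$$
where $B$ and $B_0$ are holomorphic on $\D$.
\end{lemma}
\begin{proof}
Four monomials remain: $z_1z_2z_3$, $z_2z_3y_1$, $z_1z_3y_2$ and $z_3y_1y_2$. We abbreviate $E_l=e_{n_l}$ and $E_{-l}=e_{-n_l}$ for $l=1,\dots,4$. The symbol ``hol'' denotes terms that are holomorphic on $\D$ and independent of $\Phi$. As in Lemma \ref{lem:holo}, each linear problem below has a unique formal solution; for the first one this follows from \eqref{nonres0}.

By \eqref{recursion}, \eqref{resolvent} and Lemma \ref{lem:nonres},
\begin{equation}\label{second}
U_{z_1z_2},\ U_{z_1z_3},\ U_{z_2z_3},\ U_{z_{-1}z_{-2}}=o(1).
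\end{equation}

For $\alpha=z_1z_2z_3$, equation \eqref{recursion} is $(i\lambda-\cL)U_\alpha=\partial_xG$ with $\lambda=\Delta-\omega_{n_4}$ and
\begin{align*}
G&=h'''(\varphi)E_1E_2E_3+h''(\varphi)\big(U_{z_1z_2}E_3+U_{z_1z_3}E_2+U_{z_2z_3}E_1\big)\\
&=h'''(\varphi)\,\fe^{i(m-n_4)x}+o(1).
\end{align*}
Since $\lambda-d(-n_4)=O(1)$, Lemma \ref{lem:border}(i) applies with $n=-n_4$. As $(i\lambda-\cL)E_{-4}=i\Delta E_{-4}$, we obtain
\begin{equation}\label{third}
U_{z_1z_2z_3}=\frac b\Delta E_{-4}+\mathrm{hol},\qquad b=-n_4\big(V_m+o(1)\big).
\end{equation}

For $\alpha=z_2z_3y_1$, the weight is $(0,1,1)$, and the only singular input in \eqref{recursion} is $\partial_x\big(h''(\varphi)U_{z_1z_2z_3}E_{-1}\big)$. The monomial $z_1z_3y_2$ is analogous. By \eqref{resolvent},
\begin{equation}\label{fourth}
U_{z_2z_3y_1}=\frac b\Delta w_1+\mathrm{hol},\qquad U_{z_1z_3y_2}=\frac b\Delta w_2+\mathrm{hol},
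\end{equation}
where $w_1$ and $w_2$ are holomorphic and $o(1)$.

Finally, let $\alpha=z_3y_1y_2$. The singular coefficients enter \eqref{recursion} only through $h(U)_\alpha$. They enter linearly, because each of their monomials contains $z_3$. Hence
$$
(i\omega_{n_3}-\cL)U_\alpha+i\nu_{3,y_1y_2}E_3=\partial_x\Big(\frac b\Delta G^*+\mathrm{hol}\Big),
$$
where, by \eqref{second}--\eqref{fourth},
\begin{align*}
G^*&=h'''(\varphi)E_{-1}E_{-2}E_{-4}+h''(\varphi)\big(U_{z_{-1}z_{-2}}E_{-4}+w_1E_{-2}+w_2E_{-1}\big)\\
&=h'''(\varphi)\,\fe^{i(n_3-m)x}+o(1).
\end{align*}
Lemma \ref{lem:border}(i) with $n=n_3$ now gives
$$
\nu_{3,y_1y_2}=\frac b\Delta\,n_3\big(V_m+o(1)\big)+\mathrm{hol},
$$
which is the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}
Let $S=S_{n_1,n_2,n_3}$. Since $I_{n_1}^2=I_{n_2}^2=I_{n_3}=0$ at $v$, there are power series $S_0,S_1,S_2$ such that
\begin{equation}\label{compare}
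\nu_3+n_3\sigma=\frac{\partial Z^0}{\partial I_{n_3}}=S_0(I_1)+S_1(I_1)I_{n_1}+S_2(I_1)I_{n_2}+S(I_1)I_{n_1}I_{n_2}.
\end{equation}
Only monomials without $z_3$ contribute to \eqref{actions}. By Lemma \ref{lem:holo}, the coefficients of $I_1$, $I_{n_1}$ and $I_{n_2}$ are therefore holomorphic on $\D$ and independent of $\Phi$. The constant term of $I_1$ in $\A$ is $p(\eps)$. For $l=1,2$, the action $I_{n_l}$ is a multiple of $y_l$. By Lemma \ref{lem:floquet}, its coefficient of $y_l$ is
$$
\kappa_l=i\,\varpi(e_{-n_l},e_{n_l})=\frac1{n_l}+O(N^{-2}),
$$
which has no zeros for large $r$.

We compare in turn the coefficients of $1$, $y_1$ and $y_2$ in \eqref{compare}, using Taylor's formula in the nilpotent part of $I_1$. Derivatives are recovered from $S_j'\circ p=(S_j\circ p)'/p'$ and \eqref{p}. We find that $S_0\circ p$, $S_1\circ p$, $S_2\circ p$ and the corresponding derivatives are holomorphic on $\D$ and independent of $\Phi$. The coefficient of $y_1y_2$ then gives
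\begin{equation}\label{S}
\kappa_1\kappa_2\,S(p(\eps))=\nu_{3,y_1y_2}+\mathrm{hol}=\frac B\Delta+\mathrm{hol}.
\end{equation}
In particular, $S$ is independent of $\Phi$.

By \eqref{criterion}, the function $\Omega-\theta m$ vanishes at $\eps_*$, and it does not vanish at $0$. By \eqref{Delta} and Hurwitz's theorem, $\Delta$ has zeros $\eps_r\to\eps_*$. Since $V_m(\eps_*)\ne0$, Lemma \ref{lem:pole} gives $B(\eps_r)\ne0$ for large $r$. So the right side of \eqref{S} has a pole at $\eps_r$.

If the radius of convergence of $S$ exceeded $2|\eps_r|^2$, then by \eqref{p} the left side of \eqref{S} would be holomorphic on a disc centred at $0$ that contains $\eps_r$. This is a contradiction. The radius is thus at most $2|\eps_r|^2\le3|\eps_*|^2$ for large $r$. \qed

\section{The non-vanishing analysis}\label{sec:nonvanishing}

By Proposition \ref{prop}, it suffices to find arbitrarily small $\eps_*\in\C$ that satisfy \eqref{criterion} for some $t$.

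\subsection{Proof of Theorem \ref{thm:power}}
Here $h(v)=\pm v^k$. Multiplying $\varphi$ and $\eps$ by a non-zero complex number does not change $\theta$, provided the coefficient of $h$ is rescaled accordingly, and it multiplies $V_m$ by a non-zero constant. We may therefore assume that $h(v)=-v^k$, and we take $\eps>0$. Then
\begin{equation}\label{positive}
\wh\varphi(n)=\frac{\wh{\varphi^k}(n)}{n^2-\sigma_0}\quad(|n|\ge2),\qquad
\theta-1=k\int\varphi^{k-1}-\eps^{-1}\wh{\varphi^k}(1).
\end{equation}

We first show that $V_m\neq0$ for all even $m>0$. The iteration that produces $\varphi$ preserves the non-negativity of the Fourier coefficients, so $\wh\varphi\ge0$. If $k$ is even, then $\wh{\varphi^k}(n+1)\ge\eps^{k-1}\wh\varphi(n)$, as one sees by taking $k-1$ factors at the frequencies $\pm1$. By induction, $\wh\varphi(n)>0$ for all $n\ge1$, and
$$
\wh{\varphi^{k-3}}(m)\ge\eps^{k-4}\wh\varphi(m)>0 .
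$$
If $k$ is odd, then $\wh{\varphi^k}(n+2)\ge\eps^{k-1}\wh\varphi(n)$. So $\wh\varphi(n)>0$ for odd $n$, and
$$
\wh{\varphi^{k-3}}(m)\ge\eps^{k-4}\wh\varphi(m-1)>0 .
$$
In both cases $V_m=-k(k-1)(k-2)\wh{\varphi^{k-3}}(m)\ne0$.

Next we show that $\theta>1$ for small $\eps>0$. Let $\psi=2\cos x$. If $k$ is odd, inserting $\varphi=\eps\psi+O(\eps^k)$ into \eqref{positive} gives
$$
\theta-1=\frac{k(k-1)}{k+1}\binom{k-1}{(k-1)/2}\eps^{k-1}+o(\eps^{k-1}).
$$
If $k$ is even, let $c_n=\wh{\psi^k}(n)$, which vanishes for odd $n$. Then $\varphi=\eps\psi+\eps^k\psi_1+O(\eps^{2k-1})$, where $\wh{\psi_1}(n)=c_n/(n^2-1)$ for $|n|\ge2$ and $\wh{\psi_1}(n)=0$ otherwise. Hence
$$
\theta-1=\eps^{2k-2}\int\Big(k(k-1)\psi^{k-2}-\frac k2\psi^k\Big)\psi_1+o(\eps^{2k-2}).
$$
By the identity $(\psi^k)''=4k(k-1)\psi^{k-2}-k^2\psi^k$, the integral equals
$$
\sum_{|n|\ge2}\frac{k^2-2k-n^2}{4(n^2-1)}\,c_n^2 .
$$
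The only negative terms are those with $n=\pm k$, and each is larger than $-1$. The terms with $n=\pm(k-2)$ have $c_n=k$, and each is at least $(2k-4)/4\ge1$. So the sum is positive.

Since $\theta(0)=1$ and $0<\delta_t\to0$, the intermediate value theorem gives, for large $t$, a solution $\eps_*>0$ of $\theta(\eps_*)=1+\delta_t$ that tends to zero as $t\to\infty$. The integer $m$ in \eqref{delta} is even, so \eqref{criterion} holds. \qed

\subsection{Proof of Theorem \ref{thm:general}}
We continue the resonance condition analytically in $c$ up to $c=\infty$, where the travelling wave becomes a cnoidal wave of KdV. Let $f_j=f^{(j)}(c)$, now for complex $c$ with $f_2\ne0$, and put
$$
\tilde\varphi=f_2\varphi,\qquad \tilde\eps=f_2\eps,\qquad \mu_j=f_j/f_2^{\,j-1}.
$$
Equation \eqref{wave} becomes
\begin{equation}\label{rescaled}
-\tilde\varphi''+\Pi\Big(\frac12\tilde\varphi^2+\sum_{j=3}^k\frac{\mu_j}{j!}\tilde\varphi^j\Big)=\sigma_0\tilde\varphi,\qquad \wh{\tilde\varphi}(\pm1)=\tilde\eps,
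\end{equation}
and $\theta$ is unchanged. From \eqref{wave-fixed} we get $\wh{\tilde\varphi}(2)=-\tilde\eps^2/6+O(\tilde\eps^4)$ and $\sigma_0=1+(\mu_3/2-1/6)\tilde\eps^2+O(\tilde\eps^4)$. By \eqref{def-theta},
\begin{equation}\label{twist}
\theta=1-\frac{1+3\mu_3}{6}\,\tilde\eps^2+O(\tilde\eps^4).
\end{equation}

Counting degrees shows that $\mu_j\to0$ as $c\to\infty$, for all $j\ge3$. For a small rational $\rho>0$, let $\mathcal U_\rho$ be the complex plane minus the closed discs of radius $\rho$ around the zeros of the polynomial $f_2(f_2^2+3f_3)$. This set is connected. On it, the $\mu_j$ are bounded and $1+3\mu_3$ is bounded away from zero. Since $\theta$ is even in $\tilde\eps$, it follows from \eqref{twist} that, for $t\ge t_0(\rho)$, the equation $\theta=1+\delta_t$ has a unique small solution $\tilde\eps^2=\tau_t(c)$. It is holomorphic on $\mathcal U_\rho$, of size comparable to $\delta_t$, and it has a non-zero limit as $c\to\infty$.

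The function $V_m^2$ is even in $\tilde\eps$. Its value at $\tilde\eps^2=\tau_t(c)$ is therefore a holomorphic function $\mathcal V_t(c)$ on $\mathcal U_\rho$. We claim that $\mathcal V_t\not\equiv0$. Since $m\neq0$,
$$
\frac{f_2}{f_4}V_m=\wh{\tilde\varphi}(m)+\sum_{j=5}^k\frac{f_j\,f_2^{\,4-j}}{(j-3)!\,f_4}\,\wh{\tilde\varphi^{\,j-3}}(m),
$$
and the coefficients in the sum tend to zero as $c\to\infty$. In this limit, along a subsequence that fixes the sign of $\tilde\eps$, the wave $\tilde\varphi$ tends to the solution of \eqref{rescaled} with all $\mu_j=0$ and a small amplitude $\tilde\eps\ne0$.

That solution is $12\,\Pi\wp$, where $\wp$ is a Weierstrass function with period $2\pi$, shifted by half of the other period. Indeed, $\wp''=6\wp^2+\text{const}$. By the classical Fourier expansion of $\wp$ (see \cite[\S23.8]{DLMF}),
$$
\wh{\tilde\varphi}(n)=-\frac{12\,n\,\mathfrak q^n}{1-\mathfrak q^{2n}}\qquad(n\ge1),
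$$
where the nome $\mathfrak q$ is the small solution of $\tilde\eps=-12\mathfrak q/(1-\mathfrak q^2)$. As $\mathfrak q\neq0$, none of these coefficients vanishes, and the claim follows.

Thus each $\mathcal V_t$ has at most countably many zeros. We exclude these zeros for all $\rho$ and all $t\ge t_0(\rho)$, together with the zeros of $f_2(f_2^2+3f_3)$. Every remaining real $c$ lies in some $\mathcal U_\rho$. For large $t$, the number $\eps_*=\tau_t(c)^{1/2}/f_2$ satisfies \eqref{criterion}, and it tends to zero as $t\to\infty$. \qed

\subsection{Proof of Corollary \ref{cor}}
Suppose that $Z$ is the Taylor series of a function that is holomorphic on a ball around the origin of the complexified space. Then there is $\eps_1>0$ such that, for all $n_1,n_2,n_3$, the function
$$
\eps\mapsto d^6Z(2\eps\cos x)\big[\fe^{in_1x},\fe^{-in_1x},\fe^{in_2x},\fe^{-in_2x},\fe^{in_3x},\fe^{-in_3x}\big]
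$$
is holomorphic for $|\eps|<\eps_1$. By the first condition in \eqref{resonant}, its Taylor series is $S_{n_1,n_2,n_3}(\eps^2)/(n_1n_2n_3)$. Hence all these series have radius of convergence at least $\eps_1^2$, contrary to the theorems. \qed

\section{Conclusion}\label{sec:conclusion}
We have shown that every Birkhoff normal form of the periodic gKdV equation diverges, at the origin for the powers $k\ge4$ and at all but countably many constants for general polynomials of degree at least four. The divergence already appears in the terms that are linear in three high-frequency actions. These terms are the same for all normalizations, and they have poles at arbitrarily small values of the first action. The poles mark the amplitudes at which a travelling wave brings four short waves into resonance.

\begin{thebibliography}{99}

\bibitem{BG} D. Bambusi and B. Gr\'ebert, Birkhoff normal form for partial differential equations with tame modulus, Duke Math. J. 135 (2006), 507--567.

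\bibitem{BeG} J. Bernier and B. Gr\'ebert, Long time dynamics for generalized Korteweg--de Vries and Benjamin--Ono equations, Arch. Ration. Mech. Anal. 241 (2021), 1139--1241.

\bibitem{Eliasson} L. H. Eliasson, Hamiltonian systems with linear normal form near an invariant torus, in: Nonlinear Dynamics (Bologna, 1988), World Scientific, 1989, 11--29.

\bibitem{FF} G. Farr\'e and B. Fayad, Instabilities for analytic quasi-periodic invariant tori, arXiv:1912.01575.

\bibitem{Fayad} B. Fayad, Lyapunov unstable elliptic equilibria, J. Amer. Math. Soc. 36 (2023), 81--106.

\bibitem{Gong} X. Gong, Existence of divergent Birkhoff normal forms of Hamiltonian functions, Illinois J. Math. 56 (2012), 85--94.

\bibitem{Ito} H. Ito, Convergence of Birkhoff normal forms for integrable systems, Comment. Math. Helv. 64 (1989), 412--461.

\bibitem{KP} T. Kappeler and J. P\"oschel, KdV \& KAM, Springer, 2003.

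\bibitem{Krikorian} R. Krikorian, On the divergence of Birkhoff normal forms, Publ. Math. Inst. Hautes \'Etudes Sci. 135 (2022), 1--181.

\bibitem{KuP} S. Kuksin and G. Perelman, Vey theorem in infinite dimensions and its application to KdV, arXiv:0910.0089.

\bibitem{Mordell} L. J. Mordell, On sums of three cubes, J. London Math. Soc. 17 (1942), 139--144.

\bibitem{DLMF} F. W. J. Olver, D. W. Lozier, R. F. Boisvert and C. W. Clark (eds.), NIST Handbook of Mathematical Functions, Cambridge University Press, 2010.

\bibitem{PM} R. P\'erez-Marco, Convergence or generic divergence of the Birkhoff normal form, Ann. of Math. 157 (2003), 557--574.

\bibitem{Schmidt} W. M. Schmidt, Diophantine Approximation, Lecture Notes in Math. 785, Springer, 1980.

\bibitem{Siegel} C. L. Siegel, \"Uber die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung, Math. Ann. 128 (1954), 144--170.

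\bibitem{ZS} V. E. Zakharov and E. I. Schulman, On additional motion invariants of classical Hamiltonian wave systems, Phys. D 29 (1988), 283--320.

\end{thebibliography}

\end{document}
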